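\documentclass[11pt,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\rk}{rk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
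\newcommand{\bO}{\mathbf{O}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}

\title[The Deligne-Simpson Problem for Reductive Groups]{The Deligne-Simpson Problem for Reductive Groups: Fundamental Region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study character varieties of punctured Riemann surfaces for an arbitrary complex reductive group, not necessarily connected, and arbitrary conjugacy classes at the punctures. Suppose that no Levi subgroup gives a character variety of larger expected dimension. We prove that the determinant condition is then the only obstruction to the existence of a local system with the prescribed monodromies, and that the representation variety has the expected dimension. In this region, we give a necessary and sufficient numerical condition for the irreducible local systems to be dense. It is the counterpart of Crawley-Boevey's criterion for $\GL_n$. No class is assumed to be regular or semi-simple, and the eigenvalues need not be generic. As an application, we obtain an explicit condition for $\GL_n\rtimes\langle\sigma\rangle$-character varieties to be non-empty.
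\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{The Deligne-Simpson Problem}\hfill

The first question about a character variety is whether it is empty. In genus zero, this asks whether given conjugacy classes $C_1,\ldots,C_\ell$ contain elements with product $1$. The Deligne-Simpson problem asks further that these elements form an irreducible tuple.

For $\GL_n$ the answer is known. After the work of Simpson \cite{Si91}, Katz \cite{Ka} and Kostov \cite{Ko}, Crawley-Boevey \cite{CB04} attached to the classes a star-shaped quiver, a dimension vector $\alpha$ and a parameter $q$. The expected dimension of the character variety is $2p(\alpha)$, where $1-p$ is the Tits form. He conjectured that an irreducible solution exists precisely when $\alpha$ is a positive root, $q^{\alpha}=1$, and
\begin{equation}\label{CB-ineq}
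p(\alpha)>\sum_ip(\beta_i)
\end{equation}
for every non-trivial decomposition $\alpha=\sum_i\beta_i$ into positive roots with $q^{\beta_i}=1$. Sufficiency was proved by Crawley-Boevey and Shaw \cite{CBS}. Necessity was proved by Shu \cite{Shu25} and by Crawley-Boevey and Hubery \cite{CBH}, and again by Hennecart \cite{He}.

The existence of solutions rests on two things. Middle convolution moves a non-rigid problem into the fundamental region of the root system, and there one needs an existence theorem. Geometric proofs of such theorems were given by Soibelman \cite{So} and by Lee and Lee \cite{LL}.

\subsection{Other Structure Groups}\hfill

A general reductive group has neither a quiver nor a middle convolution. Soibelman \cite{So} asked for an extension of his results to such groups, and the problem is raised again in \cite{He} and \cite{Le}. The point counts of \cite{KNP} and \cite{Nam} require regular or generic classes. Jakob and Yun \cite{JY} treat all types, in a setting with one irregular and one regular singular point. Non-connected groups arise in the twisted character varieties of Boalch and Yamakawa \cite{BY}. For $\GL_n\rtimes\langle\sigma\rangle$, Shu \cite{Shu22} computed the E-polynomial for a large family of generic semi-simple classes.

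The goal of this article is to define the fundamental region for every reductive group, and to prove in it both the existence theorem and the counterpart of \eqref{CB-ineq}.

\subsection{Character Varieties and Levi Data}\label{Intro-Setup}\hfill

Let $G$ be a complex reductive group, with identity component $G^{\circ}$ and centre $Z_G$. Let $\Sigma$ be a compact Riemann surface of genus $g$ with $\ell\ge1$ points $p_1,\ldots,p_\ell$ removed. Its fundamental group $\pi$ has generators $\alpha_i$, $\beta_i$, $\gamma_j$, subject to $\prod_i[\alpha_i,\beta_i]\prod_j\gamma_j=1$. Fix a surjection $\varpi:\pi\rightarrow G/G^{\circ}$. By a \textit{representation} we mean a homomorphism $\rho:\pi\rightarrow G$ lifting $\varpi$.

Let $\cC=(C_j)_{1\le j\le\ell}$ be a tuple of $G^{\circ}$-conjugacy classes, with $C_j$ contained in the component $\varpi(\gamma_j)$. Denote by $\Rep_{\cC}$ (resp. $\Rep_{\bar{\cC}}$) the variety of representations such that $\rho(\gamma_j)$ lies in $C_j$ (resp. in its closure $\bar{C}_j$) for all $j$. The character variety is
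$$
\Ch_{\bar{\cC}}:=\Rep_{\bar{\cC}}/\!/G^{\circ}.
$$

A \textit{Levi subgroup} of $G$ is the centraliser $M=C_G(\lambda)$ of a cocharacter $\lambda$, subject to the condition that $M$ meets every component of $G$. The corresponding \textit{parabolic subgroup} $P$ consists of the $x\in G$ such that $\lambda(c)x\lambda(c)^{-1}$ has a limit as $c\to0$. A representation is \textit{irreducible} if its image lies in no parabolic subgroup other than $G$. Since $M/M^{\circ}=G/G^{\circ}$, all of these notions make sense for $M$.

\begin{Defn}
A \textit{Levi datum} of $\cC$ is a pair $(M,\cD)$, where $M$ is a Levi subgroup and $\cD=(D_j)_j$ is a tuple of $M^{\circ}$-conjugacy classes with $D_j\subset M\cap\bar{C}_j$. It is \textit{proper} if $M\ne G$. Its \textit{expected dimension} is
$$
d(M,\cD):=(2g-2)\dim M+\sum_{j=1}^{\ell}\dim D_j+2\dim Z_M.
$$
We write $d=d(G,\cC)$. We say that $\cC$ is \textit{fundamental} if $d(M,\cD)\le d$ for every proper Levi datum, and \textit{strictly fundamental} if all these inequalities are strict.
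\end{Defn}

Up to conjugation there are finitely many Levi data. The definition only involves dimensions of conjugacy classes, and does not ask whether a Levi datum comes from a representation.

Put $M^{\flat}:=[M,M^{\circ}]$. This is a connected normal subgroup of dimension $\dim M-\dim Z_M$, and $M^{\circ}/M^{\flat}$ is central in $M/M^{\flat}$. Take $A_i$, $B_i\in M$ in the components $\varpi(\alpha_i)$, $\varpi(\beta_i)$, and take $X_j\in D_j$. We say that $(M,\cD)$ satisfies the \textit{determinant condition} if
$$
\prod_{i=1}^g[A_i,B_i]\prod_{j=1}^{\ell}X_j\in M^{\flat}.
$$
This does not depend on the choices, and it is necessary for $\Rep_{\bar{\cD}}$ to be non-empty. For $\GL_n$, it says that the determinants have product $1$. It always holds for $(G,\cC)$ if $Z_G$ is finite.

\begin{Rem}
Let $G=\GL_n$, $g=0$, and let the classes be semi-simple. A Levi datum gives a decomposition $\alpha=\sum_i\beta_i$ with $d(M,\cD)=2\sum_ip(\beta_i)$, and the determinant condition reads $q^{\beta_i}=1$ for all $i$. Our inequalities are then those of \cite[Theorem 1.1]{CB01}. They hold in Kac's fundamental region, away from the proper multiples of isotropic roots (see \cite[\S 8]{CB01} and \cite{Su}). This explains the terminology.
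\end{Rem}

\subsection{Main Theorems}\hfill

\begin{Thm}\label{Thm-A}
Suppose that $\cC$ is fundamental and that $(G,\cC)$ satisfies the determinant condition. Then $\Rep_{\cC}$ is non-empty. It is dense in $\Rep_{\bar{\cC}}$, and has pure dimension $d+\dim G^{\flat}$.
\end{Thm}

\begin{Thm}\label{Thm-B}
Under the same assumptions, the following conditions are equivalent.
\begin{itemize}
\item[(i)] The irreducible representations are dense in $\Rep_{\bar{\cC}}$.
\item[(ii)] We have $d(M,\cD)<d$ for every proper Levi datum that satisfies the determinant condition.
\end{itemize}
If they hold, then $\Rep_{\cC}$ contains irreducible representations and $\Ch_{\bar{\cC}}$ has pure dimension $d$.
\end{Thm}

Thus for a semi-simple group, the Deligne-Simpson problem has a solution for every strictly fundamental tuple, whatever its eigenvalues. Here are two more consequences.

\begin{Cor}\label{Cor-Cover}
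Let $G$ be connected and semi-simple, and let $g=0$. If $\cC$ is fundamental, then $C_1C_2\cdots C_{\ell}=G$.
\end{Cor}

\begin{Cor}\label{Cor-Unip}
Let $G$ be connected, and let $\cC$ be any tuple of unipotent classes. Then the irreducible representations are dense in $\Rep_{\bar{\cC}}$ if and only if $\cC$ is strictly fundamental.
\end{Cor}

Theorem \ref{Thm-Dense} below gives a criterion for density that is valid for all tuples, but is not purely numerical.

\begin{Rem}
These results do not settle the Deligne-Simpson problem for every tuple. First, we do not decide which tuples outside the fundamental region have solutions. For $\GL_n$ this is the part done by middle convolution. Second, for $\GL_n$ the existence of one irreducible solution forces \eqref{CB-ineq}, and this fails for other groups. Three regular unipotent classes of $\PGL_2$ form a fundamental tuple that violates (ii), yet the congruence subgroup of level $2$ is an irreducible solution. This is why Theorem \ref{Thm-B} is stated in terms of density.
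\end{Rem}

\subsection{$\GL_n\rtimes\langle\sigma\rangle$-Character Varieties}\label{Intro-GL}\hfill

Let $G=\GL_n\rtimes\langle\sigma\rangle$, where $\sigma$ is the exterior involution used in \cite{Shu22}. Then $\varpi$ defines a double covering. Suppose that it is branched at $2k>0$ of the punctures, so that its genus is $\tilde{g}=2g+k-1$. We allow any number of unbranched punctures. For $X\in\GL_n$, let $f(X)$ be $n$ minus the largest algebraic multiplicity of an eigenvalue of $X$. Choose $X_j\in C_j$ and put
$$
\epsilon(\cC):=(2\tilde{g}-2)n+\sum_{j\text{ branched}}f(X_j^2)+2\sum_{j\text{ unbranched}}f(X_j).
$$
For semi-simple classes, $\epsilon(\cC)\ge0$ is Kac's condition for the $\GL_n$-problem on the covering surface.

\begin{Thm}\label{Thm-C}
Suppose that $n\ge3$ and $\epsilon(\cC)\ge4k+3$. Then $\cC$ is strictly fundamental, and $\Ch_{\bar{\cC}}$ is non-empty of pure dimension $d$. The representations that remain irreducible on the double covering are dense in $\Rep_{\cC}$.
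\end{Thm}

The bound does not depend on $n$. It holds for all $\cC$ as soon as $\tilde{g}\ge2$ and $n\ge8$.

\subsection{The Method}\hfill

We degenerate connections to Higgs fields, using the $\hbar$-connections of Deligne and Simpson \cite{Si97}. At $\hbar=0$ there is always a solution, namely the zero Higgs field. Counting equations shows that the total space has dimension at least one more than the expected dimension of a fibre. So a connection exists as soon as the fibre at $\hbar=0$ is not too large. No stability condition is imposed.

To bound this fibre, we reduce the generic member of a component to a minimal parabolic subgroup. The symplectic form on the component is then pulled back from the Levi quotient, so its rank is at most some $d(M,\cD)$. This bounds the dimension of the component. The same argument applies to representation varieties.

This extends the proofs by Laumon \cite{La}, Faltings \cite{Fa} and Ginzburg \cite{Gi} that the global nilpotent cone is isotropic. For quivers, a bound of the same shape is due to Crawley-Boevey \cite{CB03}. The use of dimension estimates for moduli stacks in the Deligne-Simpson problem comes from \cite{So}, and a degeneration to Higgs fields is used in \cite{JY}.

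\subsection*{Organisation of the Article}
Section \ref{Sec-Pre} contains the local results on conjugacy classes. In Section \ref{Sec-Rep} we bound the dimensions of the components of representation varieties. In Section \ref{Sec-Higgs} we prove the analogous bound for Higgs bundles and construct connections. The main theorems and their corollaries are proved in Section \ref{Sec-Proof}, and Theorem \ref{Thm-C} in Section \ref{Sec-GL}.

%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{Sec-Pre}

\subsection{General Notations}\hfill

Lie algebras are denoted by Gothic letters, and $\fg^x$ is the centraliser of $x$ in $\fg$. We write $\be(y)=\exp(2\pi iy)$. Let $\langle-,-\rangle$ be the trace form of a faithful representation of $G$. It is non-degenerate on the Lie algebra of every reductive subgroup.

For a parabolic subgroup $P=M\ltimes U$ defined by $\lambda$, we write $\pr$ for the projections $P\rightarrow M$ and $\fp\rightarrow\fm$. They are limits of conjugations by $\lambda(c)$, so $\pr(x)$ lies in the closure of the class of $x$. We have
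\begin{equation}\label{pr-form}
\langle v,v'\rangle=\langle\pr v,\pr v'\rangle\quad\text{for }v,v'\in\fp.
\end{equation}

Let $V$ be a vector space with a non-degenerate bilinear form, and let $W\subset V$ be a subspace on which the form has rank $r$. Since $W\cap W^{\perp}$ has dimension $\dim W-r$, we have
\begin{equation}\label{rank-ineq}
2\dim W\le\dim V+r.
\end{equation}

A \textit{base change} of a smooth irreducible variety $Z$ will mean an \'etale morphism $Z'\rightarrow Z$ with $Z'$ irreducible.

\subsection{Parabolic Subgroups}

\subsubsection{}\label{normaliser}
Let $\fp\subset\fg$ be a parabolic subalgebra whose normaliser meets every component of $G$. Then $N_G(\fp)$ is a parabolic subgroup in the sense of \S\ref{Intro-Setup}. Indeed, choose a Levi factor $\fm$ of $\fp$. Since Levi factors are conjugate, $N_G(\fp)\cap N_G(\fm)$ still meets every component. It centralises the sum $\lambda$ of the coroots of the nilradical, and this $\lambda$ defines $N_G(\fp)$.

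A Levi subgroup $C_M(\mu)$ of $M=C_G(\lambda)$ is equal to $C_G(N\lambda+\mu)$ for large $N$. Therefore a Levi datum of $(M,\cD)$ is also a Levi datum of $(G,\cC)$.

\subsubsection{}
The next lemma will produce parabolic reductions from infinitesimal automorphisms.

\begin{Lem}\label{Lem-Para}
Let $\mathfrak{s}$ be a semi-simple Lie algebra over a field $F$ of characteristic zero. Let $y\in\mathfrak{s}$ be non-zero, and suppose that the eigenvalues of $\ad y$ lie in $F$. Then there is a proper parabolic subalgebra that contains $\mathfrak{s}^y$ and is stable under all automorphisms fixing $y$.
\end{Lem}
\begin{proof}
If $y$ is nilpotent, take its Jacobson-Morozov parabolic subalgebra. Otherwise, choose a $\mathbb{Q}$-linear map $F\rightarrow\mathbb{Q}$ that does not vanish on all eigenvalues of $\ad y$. Take the sum of the generalised eigenspaces on whose eigenvalues it is non-negative.
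\end{proof}

\begin{Cor}\label{Cor-Irr}
If $\rho$ is irreducible, then $\fg^{\rho(\pi)}=\Lie Z_G$, and the $G^{\circ}$-orbit of $\rho$ is closed of dimension $\dim G^{\flat}$.
\end{Cor}
\begin{proof}
By the lemma and \S\ref{normaliser}, $\rho(\pi)$ fixes no non-zero vector in $[\fg,\fg]$. Its invariants in the centre of $\fg$ form $\Lie Z_G$, because $\varpi$ is surjective. If $\lambda(c)\rho\lambda(c)^{-1}$ has a limit, then $C_G(\lambda)$ meets every component, and so $\lambda$ is central by irreducibility. The orbit is therefore closed by the Hilbert-Mumford criterion.
\end{proof}

Irreducibility is an open condition, since flag varieties are projective.

\subsection{Bilinear Forms on Conjugacy Classes}\hfill

In this subsection $Z$ is a smooth irreducible variety. For a map $y$ defined on $Z$, we write $\dot{y}$ and $\dot{y}'$ for its derivatives along two tangent vectors at a general point.

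\subsubsection{}
The tangent space at $y$ to an adjoint orbit is $[\fg,y]$. It carries the symplectic form
$$
\omega_y([u,y],v):=\langle u,v\rangle.
$$
We write $\omega^M$ for the same form defined in $\fm$.

\begin{Lem}\label{Lem-Add}
Let $y:Z\rightarrow\fp$ be a morphism with nilpotent values. Then
$$
\omega_y(\dot{y},\dot{y}')=\omega^M_{\pr y}(\pr\dot{y},\pr\dot{y}').
$$
\end{Lem}
\begin{proof}
There are finitely many nilpotent orbits. After a base change, we may assume that $y$ takes values in one $G^{\circ}$-orbit $O$, and that $y=\Ad(m)y_0$ with $m:Z\rightarrow M^{\circ}$ and $\pr y_0$ constant. Then $y_0$ takes values in the nilradical $\mathfrak{n}$ of a fixed Borel subalgebra. The variety $O\cap\mathfrak{n}$ is Lagrangian in $O$ \cite[Theorem 3.3.7]{CG}, and subvarieties of isotropic varieties are isotropic \cite[Proposition 1.3.30]{CG}. Hence $\omega(\dot{y}_0,\dot{y}_0')=0$.

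Put $\mu=m^{-1}\dot{m}\in\fm$, so that $\dot{y}=\Ad(m)([\mu,y_0]+\dot{y}_0)$. Since $\dot{y}_0$ and $\dot{y}_0'$ lie in $\fu$, we get
$$
\omega_y(\dot{y},\dot{y}')=\langle\mu,[\mu',y_0]+\dot{y}_0'\rangle-\langle\mu',\dot{y}_0\rangle=\langle\mu,[\mu',\pr y_0]\rangle,
$$
which is the right hand side.
\end{proof}

\subsubsection{}
By right translation, the tangent space at $x$ to a conjugacy class is $(1-\Ad x)\fg$. It carries the bilinear form
$$
\eta_x((1-\Ad x)u,v):=\langle u,v\rangle.
$$

\begin{Lem}\label{Lem-Mult}
Let $x:Z\rightarrow P$ be a morphism with values in one $G^{\circ}$-conjugacy class. Put $v=\dot{x}x^{-1}$ and $v'=\dot{x}'x^{-1}$. Then
$$
\eta_x(v,v')=\eta^M_{\pr x}(\pr v,\pr v').
$$
\end{Lem}
\begin{proof}
The semi-simple part of $x$ is $U$-conjugate to its projection, and a semi-simple $G^{\circ}$-class meets $M$ in finitely many $M^{\circ}$-classes. After a base change we can therefore write
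$$
x=px_0p^{-1},\qquad x_0=s\exp(y),
$$
where $s\in M$ is constant and semi-simple, $p:Z\rightarrow P^{\circ}$, and $y:Z\rightarrow\fp\cap\fg^s$ is nilpotent. Write $(e^T-1)/T=F(T)=1+TF_1(T)$. Then
$$
\Ad(p)^{-1}v=(1-\Ad x_0)\mu+v_0,\qquad\mu=p^{-1}\dot{p}\in\fp,\qquad v_0=F(\ad y)\dot{y}.
$$
For any tangent vector $w$ at $x_0$, we have
$$
\eta((1-\Ad x_0)\mu,w)=\langle\mu,w\rangle,\qquad\eta(w,(1-\Ad x_0)\mu')=-\langle\Ad(x_0)^{-1}w,\mu'\rangle.
$$
If $\dot{y}=[u,y]$ with $u\in\fg^s$, then $v_0=(1-\Ad x_0)u$, and so
$$
\eta(v_0,v_0')=\langle u,F(\ad y)\dot{y}'\rangle=\omega_y(\dot{y},\dot{y}')+\langle\dot{y},F_1(\ad y)\dot{y}'\rangle.
$$
The same three formulas hold in $M$ for $\pr x$. Their right hand sides agree with those above, by \eqref{pr-form} and by Lemma \ref{Lem-Add} for the group $C_G(s)^{\circ}$.
\end{proof}

\subsection{Degeneration of a Conjugacy Class}\label{Degen}

\subsubsection{}
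Let $C$ be the $G^{\circ}$-class of an element with Jordan decomposition $s\,\be(\nu)$. The Zariski closure of the group generated by $s$ is the product of a finite group and a torus. Write $s=t\,\be(a)$ accordingly, with $t$ of finite order and $a$ in the Lie algebra of the torus. Since $\be(a)$ generates a dense subgroup of this torus,
\begin{equation}\label{non-res}
\text{$\ad a$ has no non-zero rational eigenvalue.}
\end{equation}
Put $H=C_{G^{\circ}}(t)$ and $L=C_{H^{\circ}}(a)$, and let $O_L$ be the $L$-orbit of $\nu$. For every $\nu'\in\bar{O}_L$, the element $t\,\be(a+\nu')$ lies in $\bar{C}$. By \eqref{non-res}, its centraliser in $\fg$ is $\fh^{a+\nu'}$. In particular,
\begin{equation}\label{dim-C}
\dim C=\dim G-\dim H+o,\qquad\text{where }o:=\dim H\cdot(a+\nu).
\end{equation}

\subsubsection{}
We use the family that underlies the induction of nilpotent orbits \cite{LS}, \cite{BK}. Let $Q\subset H^{\circ}$ be a parabolic subgroup with Levi factor $L$, and let $\fv$ be the nilradical of its Lie algebra. Define
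$$
\bO:=\{(\hbar,\Ad(h)(\hbar a+y))\mid\hbar\in\C,\ h\in H,\ y\in\bar{O}_L+\fv\}\subset\C\times\fh.
$$
It is closed, because $H/Q$ is projective. If $\hbar\ne0$, every element of $\hbar a+\bar{O}_L+\fv$ is $Q$-conjugate to an element of $\hbar a+\bar{O}_L$. So the fibre over $\hbar$ is
$$
\bO_{\hbar}=\hbar\cdot\Ad(H)(a+\bar{O}_L).
$$
It follows that $\bO$ has pure dimension $o+1$, and that each of its components dominates $\C$. The fibre $\bO_0$ contains $0$, consists of nilpotent elements, and has dimension at most $o$.

The next lemma says that this degeneration creates no larger classes in Levi subgroups.

\begin{Lem}\label{Lem-Mackey}
Let $M=C_G(\lambda)$ be a Levi subgroup containing $t$, and put $M_H=M\cap H^{\circ}$. For every $y\in\bO_0\cap\fm$, there is an $M^{\circ}$-conjugacy class $D\subset M\cap\bar{C}$ such that
$$
\dim D\ge\dim M-\dim M_H+\dim M_H\cdot y.
$$
\end{Lem}
\begin{proof}
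The cocharacter $\lambda$ takes values in $H^{\circ}$, and defines there a parabolic subgroup $P_H$ with Levi factor $M_H$. We are free to conjugate the triple $(a,O_L,Q)$ by $H$, and we do so three times.

First we arrange that $y\in\bar{O}_L+\fv$. The group $P_H\cap Q$ contains a maximal torus $T$ of $H^{\circ}$. Next we conjugate by the unipotent radical of $Q$ so that $T\subset L$. This does not change $\bar{O}_L+\fv$. Finally we conjugate the triple and $T$ by the unipotent radical of $P_H$ so that $T\subset M_H$. Now $a\in\Lie T$, the cocharacter $\lambda$ takes values in $T$, and there is an element $y'\in(\bar{O}_L+\fv)\cap\Lie P_H$ with $\pr y'=y$.

Both $\bar{O}_L$ and $\fv$ are closed and stable under $\lambda$. Taking the limit of the two components of $y'$ gives
$$
y\in\nu'+(\fv\cap\fm),\qquad\nu'\in\bar{O}_L\cap\fm.
$$
Let $O'$ be the $(L\cap M_H)$-orbit of $\nu'$. The orbit $M_H\cdot y$ lies in the image of $M_H\times^{Q\cap M_H}(O'+\fv\cap\fm)$. Therefore
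$$
\dim M_H\cdot y\le\dim O'+2\dim(\fv\cap\fm)=\dim M_H\cdot(a+\nu').
$$
Take for $D$ the $M^{\circ}$-class of $t\,\be(a+\nu')$, and apply \eqref{dim-C} in $M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Dimensions of Representation Varieties}\label{Sec-Rep}

In this section $\cC$ is arbitrary.

\subsection{Parabolic Cohomology}\hfill

Let $\rho\in\Rep_{\cC}$ and $x_j=\rho(\gamma_j)$. A tangent vector to $\Rep_{\cC}$ gives a cocycle $\xi(\gamma)=\dot{\rho}(\gamma)\rho(\gamma)^{-1}$ with $\xi(\gamma_j)\in(1-\Ad x_j)\fg$. The classes of such cocycles form the parabolic cohomology $H^1_{\mathrm{par}}(\rho)$. It is the image of $H^1_c(\Sigma,\fg)$ in $H^1(\Sigma,\fg)$. With $h^0=\dim\fg^{\rho(\pi)}$, the Euler characteristic gives
\begin{equation}\label{dim-par}
\dim H^1_{\mathrm{par}}(\rho)=(2g-2)\dim G+\sum_j\dim C_j+2h^0.
\end{equation}

Poincar\'e duality gives a non-degenerate pairing on $H^1_{\mathrm{par}}(\rho)$ (see \cite{GHJW}). Fix a $2$-chain $c$ of the group $\pi$ that represents the fundamental class relative to the $\gamma_j$. Writing $\xi(\gamma_j)=(1-\Ad x_j)u_j$ lifts $\xi$ to a relative cocycle. So the pairing is
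\begin{equation}\label{cup}
(\xi,\xi')\longmapsto(\xi\cup\xi')(c)\pm\sum_j\eta_{x_j}(\xi(\gamma_j),\xi'(\gamma_j)),
\end{equation}
where $(\xi\cup\xi')(\gamma,\delta)=\langle\xi(\gamma),\Ad\rho(\gamma)\xi'(\delta)\rangle$ and the sign depends only on conventions.

\subsection{The Dimension Estimate}\hfill

Suppose that $\Rep_{\bar{\cC}}$ is non-empty. Then the determinant condition holds, and $\Rep_{\bar{\cC}}$ is a fibre of a morphism from an irreducible variety of dimension $2g\dim G+\sum_j\dim C_j$ to $G^{\flat}$. Every irreducible component $Z$ therefore satisfies
\begin{equation}\label{lower}
\dim Z\ge d+\dim G^{\flat}.
\end{equation}

We say that a Levi datum $(M,\cD)$ is \textit{realised} if $\Rep_{\cD}$ contains a representation that is irreducible in $M$.

\begin{Prop}\label{Prop-Betti}
Let $Z\subset\Rep_{\bar{\cC}}$ be an irreducible subvariety, and let $\cC'$ be the tuple of classes of its general point. Then there is a realised Levi datum $(M,\cD)$ of $\cC$ such that
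$$
\dim Z\le\dim G^{\flat}+\tfrac12\big(d(G,\cC')+d(M,\cD)\big).
$$
It is proper if and only if the general point of $Z$ is reducible.
\end{Prop}
\begin{proof}
We may assume that $Z$ is smooth and contained in $\Rep_{\cC'}$. Let $K$ be an algebraic closure of $\C(Z)$. Choose a minimal parabolic subalgebra of $\fg\otimes K$ among those stable under the generic representation. By \S\ref{normaliser}, after a base change and a conjugation by a map $Z\rightarrow G^{\circ}$, the family takes values in a fixed parabolic subgroup $P=M\ltimes U$. The conjugation changes the tangent cocycles only by coboundaries. By minimality, $\rho_M:=\pr\circ\rho$ is irreducible in $M$ for general $\rho\in Z$. Its local monodromies lie in $M\cap\bar{C}_j$, which is a finite union of $M^{\circ}$-classes. We may thus assume that they lie in fixed classes $D_j$.

Let $W\subset H^1_{\mathrm{par}}(\rho)$ be the image of the tangent space of $Z$ at a general point. Its elements are represented by cocycles $\xi$ with values in $\fp$. By \eqref{pr-form} and Lemma \ref{Lem-Mult}, the pairing \eqref{cup} of $\xi$ and $\xi'$ is equal to the pairing of $\pr\xi$ and $\pr\xi'$ in $H^1_{\mathrm{par}}(\rho_M)$. This last space has dimension $d(M,\cD)$, by \eqref{dim-par} and Corollary \ref{Cor-Irr}. Now \eqref{rank-ineq} gives
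$$
2\dim W\le d(G,\cC')-2\dim Z_G+2h^0+d(M,\cD).
$$
The space of coboundaries has dimension $\dim G-h^0$, so $\dim Z\le\dim G-h^0+\dim W$. The terms $h^0$ cancel, and the inequality follows.
\end{proof}

\subsection{Density of Irreducible Representations}

\begin{Thm}\label{Thm-Dense}
Suppose that $\Rep_{\bar{\cC}}$ is non-empty. The irreducible representations are dense in it if and only if $d(M,\cD)<d$ for every proper realised Levi datum. In this case $\Ch_{\bar{\cC}}$ has pure dimension $d$.
\end{Thm}
\begin{proof}
Suppose that the inequalities hold. By Proposition \ref{Prop-Betti}, a component with reducible general point would have dimension less than $d+\dim G^{\flat}$. This contradicts \eqref{lower}.

For any $\cC$, the irreducible locus is empty or of pure dimension $d+\dim G^{\flat}$, by \eqref{lower} and Proposition \ref{Prop-Betti}. Its orbits are closed and of the largest possible dimension, so they are fibres of the quotient map. Its image $\Ch^{\mathrm{irr}}\subset\Ch_{\bar{\cC}}$ is therefore open, and is empty or of pure dimension $d$.

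Now suppose that the irreducible representations are dense. Then $\Ch^{\mathrm{irr}}$ is dense, so its complement has dimension less than $d$. Let $(M,\cD)$ be proper and realised. By the previous paragraph applied to $M$, the variety $\Ch_{\bar{\cD}}$ has dimension at least $d(M,\cD)$. For a reductive subgroup $M\subset G$, the morphism $M^N/\!/M\rightarrow G^N/\!/G$ is finite for all $N$ (\cite{Vi}, \cite[Theorem 1.1]{Ma}). Hence $\Ch_{\bar{\cD}}\rightarrow\Ch_{\bar{\cC}}$ has finite fibres. Its image misses $\Ch^{\mathrm{irr}}$, and so $d(M,\cD)<d$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{From Higgs Bundles to Connections}\label{Sec-Higgs}

The goal of this section is the following statement.

\begin{Prop}\label{Prop-Exist}
Suppose that $Z_G$ is finite and that $\cC$ is fundamental. Then $\Rep_{\bar{\cC}}$ is non-empty.
\end{Prop}

We keep these assumptions throughout the section. We attach $t_j$, $a_j$, $H_j$, $o_j$ and $\bO_j$ to the class $C_j$ as in \S\ref{Degen}.

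\subsection{Bundles on an Orbifold Curve}

\subsubsection{}
Let $N$ be a common multiple of the orders of the $t_j$. Let $\cX$ be the compact orbifold curve obtained from $\Sigma$ by adding each $p_j$ with a cyclic stabiliser of order $N$. Near $p_j$ we use a coordinate $w$, with $z=w^N$ a coordinate on the underlying surface. The homomorphism $\varpi$ defines a connected $G/G^{\circ}$-torsor $\tilde{\cX}\rightarrow\cX$.

By a \textit{bundle} we mean a principal $G$-bundle $E$ on $\cX$ together with an isomorphism $E/G^{\circ}\cong\tilde{\cX}$. We require that near $p_j$ it be isomorphic to the holomorphic bundle underlying the flat bundle with monodromy $t_j$ along $\gamma_j$. Such an isomorphism is called a \textit{frame}. Two frames differ at $p_j$ by an element of $H_j$.

\subsubsection{}
Bundles exist. Since $\pi$ is free, $\varpi$ has a lift to $G$, which gives a flat bundle outside small discs around the $p_j$. Its monodromy along $\gamma_j$ lies in the same component as $t_j$. Along the boundary circle, it is therefore smoothly isomorphic to the local model. We glue, and choose a smooth connection that is the flat one near each $p_j$. Its $(0,1)$-part defines a holomorphic structure, and the result is algebraic by GAGA.

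The stack of bundles is algebraic and locally of finite type \cite[Theorem 1.2]{HR}. It is smooth because $H^2(\ad E)=0$. So there is a family $(E_b)_{b\in B}$ over a smooth irreducible affine variety, whose Kodaira-Spencer map
$$
T_bB\longrightarrow H^1(\ad E_b)
$$
is surjective for every $b$.

\subsubsection{}
Let $\Omega$ be the sheaf of $1$-forms on $\cX$ with logarithmic poles at the $p_j$. In a frame, a section of $\ad E\otimes\Omega$ is written $y(w)\,dz/z$, and has a \textit{residue} $y(0)\in\fh_j$. The sections with zero residues form the Serre dual of $\ad E$.

Write $\chi=\chi(\ad E)$. The bundle $\ad E$ is self-dual, so it has degree zero and its non-trivial local weights come in inverse pairs. The orbifold Riemann-Roch formula and Serre duality give
\begin{equation}\label{RR}
-2\chi=(2g-2)\dim G+\sum_j(\dim G-\dim H_j),\qquad\chi(\ad E\otimes\Omega)=-\chi+\sum_j\dim H_j.
\end{equation}
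By \eqref{dim-C},
\begin{equation}\label{d-chi}
d=-2\chi+\sum_jo_j.
\end{equation}

\subsection{The Space of $\hbar$-Connections}\hfill

A logarithmic $\hbar$-connection on $E$ is written in a frame as $\nabla=\hbar\,d-y(w)\,dz/z$. Its residue $y(0)\in\fh_j$ is well defined up to $H_j$. Let $Y$ be the variety of triples $(b,\hbar,\nabla)$, where $\nabla$ is a logarithmic $\hbar$-connection on $E_b$ such that
$$
(\hbar,\res_j\nabla)\in\bO_j\quad\text{for all }j.
$$
Its fibre $Y_0$ over $\hbar=0$ consists of Higgs fields with nilpotent residues. It contains the zero Higgs fields, so $Y$ is non-empty.

\begin{Lem}\label{Lem-Lower}
Every irreducible component of $Y$ has dimension at least $\dim B+\chi+d+1$.
\end{Lem}
\begin{proof}
Choose an effective divisor $S$ in $\Sigma$ such that $H^1(\ad E_b\otimes\Omega(S))=0$ for all $b$. Allow $\nabla$ to have further poles bounded by $S$, and drop the conditions on the residues. The resulting triples form a vector bundle over $B$ of rank
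$$
1+\chi(\ad E\otimes\Omega)+\deg S\cdot\dim G.
$$
Removing the poles along $S$ imposes $\deg S\cdot\dim G$ equations. \'Etale locally on $B$, the condition at $p_j$ is the inverse image of $\bO_j$. This has pure codimension $\dim H_j-o_j$ in the smooth variety $\C\times\fh_j$, so the condition lowers the dimensions of the components by at most this amount. By \eqref{RR}, every component of $Y$ has dimension at least $\dim B+1-\chi+\sum_jo_j$. Now use \eqref{d-chi}.
\end{proof}

\subsection{Deformations of Higgs Bundles}\label{Def-Higgs}\hfill

Let $\varphi$ be a section of $\ad E\otimes\Omega$ with residues $y_j$. The first order deformations of $(E,\varphi)$ that keep the residues in their orbits are classified by $\HH^1(\cK)$, where
$$
\cK=\Big[\ad E\xrightarrow{\ [-,\varphi]\ }\{\psi\in\ad E\otimes\Omega\mid\res_j\psi\in[\fh_j,y_j]\}\Big].
$$
We regard both terms as vector bundles on the underlying Riemann surface. The Serre dual of $\cK$ is its subcomplex
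$$
\cK'=\Big[\{u\in\ad E\mid u(p_j)\in\fh_j^{y_j}\}\longrightarrow\{\psi\in\ad E\otimes\Omega\mid\res_j\psi=0\}\Big].
$$
The quotient $\cK/\cK'$ is the sum of the acyclic complexes $\fh_j/\fh_j^{y_j}\rightarrow[\fh_j,y_j]$. Hence $\HH^1(\cK)$ carries a non-degenerate pairing, and $\HH^2(\cK)$ is dual to $\HH^0(\cK)$. With $h^0=\dim\HH^0(\cK)$, we get
\begin{equation}\label{dim-HH}
\dim\HH^1(\cK)=-2\chi+\sum_j\dim H_j\cdot y_j+2h^0.
\end{equation}

We need a formula for the pairing. Represent a class by a Dolbeault cocycle $(\xi,\psi)$, where the $(0,1)$-form $\xi$ vanishes near the $p_j$. Write $\res_j\psi=[u_j,y_j]$. Choose a smooth section $u$ of $\ad E$ that is equal to $u_j$ in a frame near $p_j$. Subtracting the coboundary of $u$ gives a cocycle of $\cK'$, which is paired with $(\xi',\psi')$ by integration. By the cocycle equation for $(\xi',\psi')$, the terms involving $u$ add up to $\pm\int\bar{\partial}\langle u,\psi'\rangle$. Stokes' formula then shows that the pairing is
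\begin{equation}\label{Serre}
\int_{\cX}\big(\langle\xi,\psi'\rangle-\langle\xi',\psi\rangle\big)+\kappa\sum_j\omega_{y_j}(\res_j\psi,\res_j\psi'),
\end{equation}
for a constant $\kappa$ that does not depend on the group or on the Higgs bundle.

The formulas \eqref{RR}, \eqref{dim-HH} and \eqref{Serre} do not use the finiteness of $Z_G$. They also apply to Levi subgroups.

\subsection{The Fibre at $\hbar=0$}

\begin{Lem}\label{Lem-Upper}
We have $\dim Y_0\le\dim B+\chi+d$.
\end{Lem}
\begin{proof}
Let $Z\subset Y_0$ be a smooth irreducible subvariety. We may assume that along $Z$ each residue $y_j$ stays in one $H_j$-orbit. This orbit has dimension at most $o_j$.

\textit{Step 1: a minimal reduction.} Let $K$ be an algebraic closure of $\C(Z)$, and consider the generic Higgs bundle $(E,\varphi)$ on $\cX_K$. Among the subbundles of parabolic subalgebras of $\ad E$ in which $\varphi$ takes its values, choose one of minimal rank. It gives a reduction of $E$ to some $N_G(\fp)$. This group meets every component of $G$, since $\tilde{\cX}$ is connected. By \S\ref{normaliser} it is a parabolic subgroup $P=M\ltimes U$, possibly equal to $G$. Let $(E_M,\varphi_M)$ be the induced $M$-Higgs bundle, and let $\cK_M$ be its deformation complex. We claim that
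\begin{equation}\label{H0-M}
\dim\HH^0(\cK_M)=\dim Z_M.
\end{equation}

The bundle $\ad E_M$ is the sum of its centre and its derived algebra. The centre becomes trivial on $\tilde{\cX}$, so its global sections form $\Lie Z_M\otimes K$. Suppose that a non-zero section $u$ of the derived algebra commutes with $\varphi_M$. The eigenvalues of $\ad u$ are constant, because the curve is proper. Lemma \ref{Lem-Para}, over the function field of $\cX_K$, gives a proper parabolic subalgebra containing $\varphi_M$. It extends to a subbundle of parabolic subalgebras, since flag varieties are projective. Its inverse image under $\pr$ contradicts minimality. This proves \eqref{H0-M}.

After a base change, the reduction to $P$ is defined over $Z$, and \eqref{H0-M} holds at every point. The elements of $P$ of order dividing $N$ form finitely many $P^{\circ}$-classes, each of which meets $M$. So we may conjugate the data attached to $C_j$, and assume that $t_j\in M$ and that the frames are compatible with the reduction. Then $y_j\in\fp\cap\fh_j$, and the residue of $\varphi_M$ is $\pr y_j\in(\bO_j)_0\cap\fm$. We may assume that it also stays in one orbit.

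Apply Lemma \ref{Lem-Mackey} to each $\pr y_j$, and let $\cD$ be the resulting tuple. By \eqref{RR}, \eqref{dim-HH} and \eqref{H0-M} for the group $M$,
\begin{equation}\label{HM-bound}
\dim\HH^1(\cK_M)\le d(M,\cD)\le d.
\end{equation}
The last inequality holds because $\cC$ is fundamental. It is trivial if $M=G$.

\textit{Step 2: the rank of the pairing.} Take a general point of $Z$, lying over $b\in B$. Let $W\subset\HH^1(\cK)$ be the image of its tangent space. Near this point, trivialise the family of $P$-bundles smoothly, using the frames near the $p_j$. Differentiating the $\bar{\partial}$-operator and the Higgs field gives cocycles $(\xi,\psi)$ with values in the parabolic subbundle, and $\res_j\psi=\dot{y}_j$. Their projections are the cocycles of the family $(E_M,\varphi_M)$.

The integral in \eqref{Serre} is unchanged by $\pr$ because of \eqref{pr-form}. The other terms are unchanged by Lemma \ref{Lem-Add} for the groups $H_j^{\circ}$. So the pairing on $W$ has rank at most $\dim\HH^1(\cK_M)$. By \eqref{d-chi} and \eqref{dim-HH}, we have $\dim\HH^1(\cK)\le d+2h^0$. Therefore \eqref{rank-ineq} and \eqref{HM-bound} give
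$$
\dim W\le d+h^0.
$$

\textit{Step 3: the kernel.} A tangent vector to $Z$ with zero image in $\HH^1(\cK)$ projects to the kernel of $T_bB\rightarrow H^1(\ad E)$. This kernel has dimension $\dim B-h^1(\ad E)$. If the projection is zero, the tangent vector is a variation of $\varphi$ of the form $[u,\varphi]$, with $u\in H^0(\ad E)$. These variations form a space of dimension $h^0(\ad E)-h^0$. Adding up,
$$
\dim Z\le(\dim B+\chi-h^0)+(d+h^0).\qedhere
$$
\end{proof}

\subsection{Proof of Proposition \ref{Prop-Exist}}\hfill

By Lemmas \ref{Lem-Lower} and \ref{Lem-Upper}, we have $Y\ne Y_0$. Take a point with $\hbar\ne0$ and divide by $\hbar$. This gives a logarithmic connection on a bundle, and so a representation $\rho$.

In a suitable frame at $p_j$, the connection is $d-Ny(w)\,dw/w$, with $y(0)=a_j+\nu'$ and $\nu'\in\bar{O}_L$. By \eqref{non-res}, $\ad(Ny(0))$ has no non-zero integer eigenvalue. So there is a unique holomorphic gauge transformation, equal to $1$ at $w=0$, that carries the connection to $d-y(0)\,dz/z$. By uniqueness it is equivariant under the stabiliser of $p_j$, and so it is a change of frame. The horizontal sections in the new frame are given by $z^{y(0)}$. Hence $\rho(\gamma_j)$ is $G^{\circ}$-conjugate to $t_j\,\be(a_j+\nu')$, which lies in $\bar{C}_j$. \qed

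%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the Main Theorems}\label{Sec-Proof}

\subsection{Proof of Theorem \ref{Thm-A}}

\subsubsection{}
We first remove the assumption on the centre from Proposition \ref{Prop-Exist}. We have $G^{\circ}=Z_G^{\circ}G^{\flat}$, and the two factors have finite intersection. The group $G/G^{\flat}$ is a central extension of a finite group by a torus, so it has a finite subgroup that meets every component. Let $G_1\subset G$ be the inverse image of such a subgroup.

Choose $A_i$, $B_i\in G_1$ in the prescribed components of $G$, and choose $X_j\in C_j$. For $j<\ell$, write $X_j=z_jX_j'$ with $z_j\in Z_G^{\circ}$ and $X_j'\in G_1$. Put $z_{\ell}=(z_1\cdots z_{\ell-1})^{-1}$ and $X'_{\ell}=z_{\ell}^{-1}X_{\ell}$. By the determinant condition,
$$
\prod_i[A_i,B_i]\prod_jX_j'\in G^{\flat}.
$$
In particular $X'_{\ell}\in G_1$. Let $G'$ be the group generated by $G^{\flat}$ and the $A_i$, $B_i$, $X_j'$. It has identity component $G^{\flat}$ and finite centre, and $G=Z_G^{\circ}G'$. The chosen elements define a surjection $\pi\rightarrow G'/G^{\flat}$ and a tuple $\cC'$ of $G^{\flat}$-classes with $C_j=z_jC_j'$.

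A Levi datum $(M',\cD')$ of $\cC'$ gives the Levi datum $(Z_G^{\circ}M',(z_jD'_j)_j)$ of $\cC$. This operation raises every expected dimension by $2g\dim Z_G$, so $\cC'$ is fundamental. Proposition \ref{Prop-Exist} gives a representation in $G'$. Multiplying the image of each $\gamma_j$ by $z_j$ gives a point of $\Rep_{\bar{\cC}}$.

\subsubsection{}
Let $Z$ be an irreducible component of $\Rep_{\bar{\cC}}$, and let $\cC''$ be the tuple of classes of its general point. By \eqref{lower} and Proposition \ref{Prop-Betti},
$$
d\le\dim Z-\dim G^{\flat}\le\tfrac12\big(d(G,\cC'')+d(M,\cD)\big)\le d.
$$
So equality holds throughout, and $d(G,\cC'')=d$. Since $C_j''\subset\bar{C}_j$, this forces $\cC''=\cC$. \qed

\subsection{Proof of Theorem \ref{Thm-B}}\hfill

By Theorem \ref{Thm-A}, $\Rep_{\bar{\cC}}$ is non-empty. A realised Levi datum satisfies the determinant condition. So (ii) implies (i) by Theorem \ref{Thm-Dense}, which also gives the dimension of $\Ch_{\bar{\cC}}$. The non-empty open subset $\Rep_{\cC}$ then contains irreducible representations.

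Suppose that (ii) fails. Among the proper Levi data that satisfy the determinant condition and have $d(M,\cD)=d$, choose one with $\dim M$ minimal. Its own Levi data are Levi data of $\cC$. Therefore $\cD$ is fundamental for $M$, and it satisfies (ii) by minimality. By the first paragraph applied to $M$, the datum $(M,\cD)$ is realised. Now (i) fails by Theorem \ref{Thm-Dense}. \qed

\subsection{Proof of the Corollaries}

\subsubsection{}
For Corollary \ref{Cor-Cover}, take $x\in G$ and add to $\cC$ the class $C$ of $x^{-1}$. This raises $d$ by $\dim C$, and it raises the expected dimension of a Levi datum by at most $\dim C$. The new tuple is thus fundamental. By Theorem \ref{Thm-A}, the product $C_1\cdots C_{\ell}$ contains a conjugate of $x$, and so it contains $x$. \qed

\subsubsection{}
In Corollary \ref{Cor-Unip}, every Levi datum satisfies the determinant condition, and $\Rep_{\bar{\cC}}$ contains the trivial representation. If $\cC$ is strictly fundamental, Theorem \ref{Thm-B} applies. If not, take the proper Levi data for which $d(M,\cD)$ is largest, and choose one of them with $\dim M$ minimal. Then $d(M,\cD)\ge d$, and $\cD$ is strictly fundamental for $M$. It is realised by Theorem \ref{Thm-B}, so density fails by Theorem \ref{Thm-Dense}. \qed

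%%%%%%%%%%%%%%%%%%%%%%%
\section{The Group $\GL_n\rtimes\langle\sigma\rangle$}\label{Sec-GL}

We use the notations of \S\ref{Intro-GL}. The involution is $\sigma(X)=JX^{-t}J^{-1}$, with $J$ anti-diagonal. It preserves the diagonal torus $T$, and acts on the roots by
\begin{equation}\label{sigma-roots}
(i,j)\longmapsto(n+1-j,\,n+1-i).
\end{equation}
The centre of $G$ is finite, so the determinant condition holds.

\subsection{Counting Roots}

\begin{Lem}\label{Lem-Count}
Let $X\in T$, and let $\fu$ be the nilradical of a standard parabolic subalgebra of $\mathfrak{gl}_n$. Then at least $\frac{f(X)}{n}\dim\fu$ roots of $\fu$ are non-trivial on $X$.
\end{Lem}
\begin{proof}
Let $\mu_1,\mu_2,\ldots$ be the multiplicities of the eigenvalues, and let $\mu=n-f(X)$ be the largest. Consider a diagonal block of size $b$, in which the $l$-th eigenvalue occurs $\theta_l\mu_l$ times. Count the pairs of equal entries of $X$, one inside the block and one outside. By the concavity of $\theta(1-\theta)$, their number is
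$$
\sum_l\mu_l^2\theta_l(1-\theta_l)\le\mu\sum_l\mu_l\theta_l(1-\theta_l)\le\frac{\mu}{n}\,b(n-b).
$$
Now sum over the blocks and divide by $2$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-C}}

\subsubsection{}
Let $(M,\cD)$ be a proper Levi datum. Since $M$ meets $\GL_n\sigma$, the weights of $\lambda$ are symmetric under a change of sign. So we may assume that $M=M^{\circ}\rtimes\langle\sigma\rangle$, where $M^{\circ}$ is block diagonal with blocks of sizes
$$
n_1,\ldots,n_r,\,n_0,\,n_r,\ldots,n_1,\qquad r\ge1,\quad n_0\ge0.
$$
Put $m=n_1+\cdots+n_r$. We have
$$
\dim Z_M=r,\qquad\dim\fu=\sum_{i=1}^rn_i(n+n_0-n_i).
$$

Let $x\in D_j$, with semi-simple part $s$. We may assume that $s$ lies in $T$ or in $T\sigma$ \cite[Theorem 7.5]{St}. The $\GL_n$-class of $x$ lies in $\bar{C}_j$, and $\fg/\fm\cong\fu\oplus\fu^{\ast}$. Hence
$$
\tfrac12(\dim C_j-\dim D_j)\ge\rk(\Ad x-1\mid\fu)\ge\rk(\Ad s-1\mid\fu).
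$$
At an unbranched puncture, this is at least $\frac{f(X_j)}{n}\dim\fu$ by Lemma \ref{Lem-Count}.

At a branch point, $s$ permutes the root spaces of $\fu$ according to \eqref{sigma-roots}, which fixes exactly $m$ of these roots. An orbit of roots contributes at most one dimension to $\fu^s$, and it contributes only if its roots are trivial on $s^2$. Applying Lemma \ref{Lem-Count} to $s^2$, we get
$$
\rk(\Ad s-1\mid\fu)\ge\frac12\Big(\dim\fu+\frac{f(X_j^2)}{n}\dim\fu-m\Big).
$$

Write $\epsilon=\epsilon(\cC)$. Since $2g-2+k=\tilde{g}-1$, adding up gives
$$
\frac{d-d(M,\cD)}{2}\ge\frac{\epsilon}{2n}\dim\fu-km-r=\sum_{i=1}^r\left(n_i\Big(\epsilon\,\frac{n+n_0-n_i}{2n}-k\Big)-1\right).
$$
We have $n_i\le n/2$ and $\epsilon\ge4k+3$. If $n_i\ge2$, the $i$-th term is at least $\frac34n_i-1>0$. If $n_i=1$, it is at least $\frac{\epsilon}{3}-k-1\ge\frac{k}{3}>0$, because $n\ge3$. Therefore $\cC$ is strictly fundamental, and Theorems \ref{Thm-A} and \ref{Thm-B} apply.

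\subsubsection{}
It remains to consider the restriction to the covering. Let $\rho\in\Rep_{\cC}$ be irreducible, and suppose that its restriction to $\ker\varpi$ is reducible on $\C^n$. The orbit of $\rho$ is closed, so the Zariski closure of its image is reductive \cite{Ri}. The restriction is therefore semi-simple, and its commutant $\mathcal{A}\subset\mathfrak{gl}_n$ contains an idempotent $e$ of rank $b$, with $0<b<n$.

An element of $\rho(\pi)\cap\GL_n\sigma$ acts on $\mathfrak{gl}_n$ by $y\mapsto-y^{\ast}$, where $\ast$ is an anti-automorphism that restricts to an involution of $\mathcal{A}$. By Corollary \ref{Cor-Irr}, no non-zero $y\in\mathcal{A}$ satisfies $y^{\ast}=-y$. Hence $e^{\ast}=e$, and $\rho$ takes values in $R=C_G(1-2e)$. This group has finite centre and identity component $\GL_b\times\GL_{n-b}$, and $\rho$ is irreducible in it.

Let $\cD$ be the tuple of $R^{\circ}$-classes of $\rho$, and define $d(R,\cD)$ by the same formula as for Levi data. The elements of $R\setminus R^{\circ}$ exchange the two off-diagonal blocks. By Lemma \ref{Lem-Count}, the difference $\dim C_j-\dim D_j$ is at least $b(n-b)(1+f(X_j^2)/n)$ at a branch point, and at least $2b(n-b)f(X_j)/n$ at an unbranched puncture. Thus
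$$
d-d(R,\cD)\ge\frac{\epsilon}{n}\,b(n-b)>0.
$$
By Proposition \ref{Prop-Betti} for $R$, the $\GL_n$-conjugates of the irreducible representations in $\Rep_{\cD}$ form a set of dimension at most $d(R,\cD)+\dim G<d+\dim G$. There are finitely many pairs $(R,\cD)$ up to conjugation, and $\Rep_{\cC}$ has pure dimension $d+\dim G$. So these representations are nowhere dense. \qed

\begin{Rem}
The hypothesis cannot be weakened to $\epsilon(\cC)>0$. Let $n\ge4$ be even, $g=0$ and $\ell=2k=4$. Take three times the class of $\sigma$, whose centraliser is symplectic, and once the class of $\diag(c,1,\ldots,1,c^{-1})\sigma$ with $c^4\ne1$. Then $\epsilon(\cC)=2$ and $d=-2$, so there is no irreducible representation.
\end{Rem}

\end{document}
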